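\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Observation in Lipschitz domains]{Observation from measurable sets in Lipschitz domains: a positive result and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for $\p_t+(-\Delta)^m$ is observable from every space-time set of positive measure when the Lipschitz constant of the domain is less than $\cot(\pi/4m)$. We also construct, for each $n\ge4$, a bounded Lipschitz domain in $\R^n$ where the heat equation is not null controllable from any compact subset at any time.
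\end{abstract}
\maketitle

\section{Introduction}\label{S:1}

Let $\Omega\subset\R^n$ be a bounded domain and $m\ge1$. Escauriaza, Montaner and Zhang proved in \cite[Theorem 1]{EMZ} that, if $\p\Omega$ is analytic, the solutions to
\begin{equation}\label{E:evol}
\begin{cases}
\p_tu+(-\Delta)^mu=0,&\text{in }\Omega\times(0,T),\\
u=\nabla u=\dots=\nabla^{m-1}u=0,&\text{on }\p\Omega\times(0,T),\\
u(0)=u_0\in L^2(\Omega),
\end{cases}
\end{equation}
satisfy
\begin{equation}\label{E:obs}
\|u(T)\|_{L^2(\Omega)}\le N\int_{\mathcal D}|u(x,t)|\,dxdt
\end{equation}
for each measurable $\mathcal D\subset\Omega\times(0,T)$ of positive measure, with $N$ independent of $u$.

Here we study how far the hypothesis on $\p\Omega$ can be relaxed. The natural conjecture is that \eqref{E:obs} holds in every bounded Lipschitz domain. We prove it for all $m$ under an explicit bound on the Lipschitz constant. We then disprove it in general, already for the heat equation and open sets $\mathcal D$.

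We call $\Omega$ an $L$-Lipschitz domain if, near each boundary point and after a rotation, it is the region above the graph of a function with Lipschitz constant at most $L$. The operator in \eqref{E:evol} is the one with form domain $H^m_0(\Omega)$. Its orthonormal eigenfunctions are $e_j$, with eigenvalues $\mu_j^{2m}$, and $E_\mu$ is the span of the $e_j$ with $\mu_j\le\mu$. Unlabelled norms are $L^2$ norms, and
\[
\gamma_L=\frac{\pi}{2\arctan(1/L)}.
\]

\begin{theorem}\label{T:1}
Let $m\ge1$, $0<T\le1$, and let $\Omega$ be a bounded $L$-Lipschitz domain with $L<\cot(\pi/4m)$. For every measurable $\mathcal D\subset\Omega\times(0,T)$ of positive measure there is $N=N(\Omega,T,m,\mathcal D)$ such that \eqref{E:obs} holds for all solutions to \eqref{E:evol}.
\end{theorem}

\begin{remark}\label{R:1}
The hypothesis says that $\gamma_L<2m$. It holds for all $m$ in a $C^1$ domain, and for all large $m$ in any given Lipschitz domain. If $\mathcal D=\omega\times(0,T)$ and $\gamma_L<\gamma<2m$, the constant is $e^{N/T^{\gamma/(2m-\gamma)}}$, with $N=N(\Omega,m,\gamma,|\omega|)$. For $C^1$ domains the power of $T$ is thus arbitrarily close to the value $1/(2m-1)$ found in \cite{EMZ} for analytic ones.
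\end{remark}

The second result shows that the restriction on $L$ cannot be dropped.

\begin{theorem}\label{T:2}
For each $n\ge4$ there are a bounded Lipschitz domain $\Omega\subset\R^n$ and a compact set $\Sigma\subset\p\Omega$ of dimension $n-2$ with the following property. If $T>0$ and $\omega\subset\Omega$ is a measurable set with $\overline\omega\cap\Sigma=\emptyset$, there is no $N$ such that
\[
\|u(T)\|_{L^2(\Omega)}\le N\|u\|_{L^2(\omega\times(0,T))}
\]
holds for all solutions to \eqref{E:evol} with $m=1$. In particular, \eqref{E:obs} fails for $\mathcal D=\omega\times(0,T)$.
\end{theorem}

\begin{remark}
We do not know whether there is such an example when $n=2,3$ or when $m\ge2$. We do not claim that $\cot(\pi/4m)$ is the exact threshold, and we do not reach the endpoint power in Remark \ref{R:1}.
\end{remark}

The closest earlier result for $m=1$ is due to Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ}. They proved \eqref{E:obs} and the spectral inequality of Lebeau and Robbiano \cite{LR} in locally star-shaped Lipschitz domains, and noted that this covers $L<\frac12$. Theorem \ref{T:1} covers $L<1$, and Theorem \ref{T:2} shows that their geometric hypothesis cannot be removed. Some other Lipschitz domains are treated in \cite{BP}. In smoother domains, \cite{BM} allows Lipschitz coefficients and \cite{WZ} allows bounded space-time potentials. For $m=2$, Le Rousseau and Robbiano \cite{LRR} proved the sharp spectral inequality when $\p\Omega$ is $C^\infty$; see also \cite{ZR}. For $m\ge3$ the corresponding question is recorded as open in \cite{Cardona}, and the results we know of \cite{AE,EMZ,EMZ2} assume an analytic boundary.

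As in \cite{AEWZ,EMZ}, the proof of Theorem \ref{T:1} uses the telescoping series of \cite{Miller,PW} and the following estimate of Vessella \cite{Vessella}; see also \cite[\S3]{AE} and \cite[Lemma 1]{EMZ}.

\begin{lemma}\label{L:vessella}
Let $\Omega'\Subset\Omega''$ be bounded domains and let $\omega\subset\Omega'$ have measure at least $\omega_0>0$. If $|\p^\beta f|\le M\rho^{-|\beta|}|\beta|!$ in $\Omega''$ for all $\beta$, then
\[
\|f\|_{L^\infty(\Omega')}\le NM^{1-\theta}\|f\|_{L^1(\omega)}^\theta,
\]
where $N$ and $\theta\in(0,1)$ depend only on $\Omega'$, $\Omega''$, $\rho$ and $\omega_0$.
\end{lemma}

The new ingredient is the next lemma. Propagation of smallness along interior cones is classical, see \cite{ARRV}. The point here is that it may be stopped at distance $1/\mu$ from $\p\Omega$, so that no boundary Carleman estimate is needed.

\begin{lemma}\label{L:spectral}
Let $\Omega$ be a bounded $L$-Lipschitz domain, $m\ge1$, $\gamma>\gamma_L$ and $\omega_0>0$. There is $N=N(\Omega,m,\gamma,\omega_0)$ such that
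\[
\|f\|_{L^2(\Omega)}\le e^{N(1+\mu^\gamma)}\|f\|_{L^1(\omega)},
\]
when $\mu>0$, $f\in E_\mu$ and $\omega\subset\Omega$ has measure at least $\omega_0$.
\end{lemma}

Theorem \ref{T:2} comes from quasimodes whose errors are much smaller than the heat dissipation.

\begin{lemma}\label{L:quasi}
There are a bounded Lipschitz domain $\Omega\subset\R^4$, a $2$-torus $\Sigma\subset\p\Omega$, numbers $\lambda_j\to\infty$ and functions $U_j\in H^1_0(\Omega)$, with supports shrinking to $\Sigma$, such that for some $C>0$
\[
\|U_j\|=1,\qquad\|(\Delta+\lambda_j)U_j\|\le e^{-\lambda_j^{3/2}/C}.
\]
\end{lemma}

The domain is a thin wedge with edge $\Sigma$. Rotation along one circle of $\Sigma$ traps a wave near the edge. One face of the wedge carries grooves that wind obliquely around the other circle. They support a surface wave whose rate of decay along the face is set by the size of the grooves. By shrinking the grooves repeatedly we make that rate as large as we need.

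Raising a decay rate in repeated steps is the idea of the counterexamples of Pli\'s \cite{Plis} and Filonov \cite{Filonov}, where the coefficients vary and the domain does not. Our surface wave is a relative of the perfect blazing of diffraction gratings \cite{HST}. Errors are removed by H\"ormander's duality between Carleman estimates and solvability \cite[Ch. VIII]{H}.

Section \ref{S:2} contains the proofs of Lemma \ref{L:spectral} and Theorem \ref{T:1}. Section \ref{S:3} builds the surface waves and Section \ref{S:4} the correction procedure. They are combined in Section \ref{S:5} to prove Lemma \ref{L:quasi} and Theorem \ref{T:2}. Section \ref{S:6} states the consequences for control.

\section{Observability for higher order equations}\label{S:2}

\begin{proof}[Proof of Lemma \ref{L:spectral}]
We may assume that $\mu\ge1$, $f=\sum a_je_j$ and $\|f\|=1$. For each of the $m$ roots $z$ of $z^m=\mu_j^{2m}$, set
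\[
e_{j,z}=\frac1m\sum_{q=0}^{m-1}z^{-q}(-\Delta)^qe_j .
\]
Then $-\Delta e_{j,z}=ze_{j,z}$ and $\sum_ze_{j,z}=e_j$. Hence
\[
U(x,y)=\sum_{j,z}a_je_{j,z}(x)\cosh(\sqrt z\,y)
\]
is harmonic in $\Omega\times\R$ and $U(\cdot,0)=f$. Interior elliptic estimates and the bound $\dim E_\mu\le C\mu^n$ give
\begin{equation}\label{E:U}
|U(x,y)|\le\big(C\mu/\dist(x,\p\Omega)\big)^Ce^{\mu|y|}.
\end{equation}

If a harmonic function is bounded by $M$ in the ball $B_r\subset\R^{n+1}$, the term of degree $l$ in its homogeneous expansion is bounded there by $C(l+1)^nM$. Its restriction to a line through the center therefore extends holomorphically to the disc of radius $r$. The extension is bounded by $C_\epsilon M$ in the disc of radius $(1-\epsilon)r$.

Let $\vartheta_0=\arctan(1/L)$, and fix $\vartheta<\vartheta_0$ with $\pi/2\vartheta<\gamma$. There is $h\in(0,1)$ such that for each $x_1\in\Omega$ there is a unit vector $\xi$ with
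\[
B_{r\sin\vartheta_0}(x+r\xi)\subset\Omega,\quad\text{when }x\in\Omega\cap B_h(x_1),\ 0<r\le h .
\]
A complex number $\zeta$ with argument $\varphi$ lies at distance $r|\sin\varphi|$ from $r=|\zeta|/\cos\varphi$. Thus $g(\zeta)=f(x+\zeta\xi)$ extends holomorphically to the sector
\[
S=\{|\arg\zeta|<\vartheta,\ |\zeta|<h_1\},\qquad h_1=h\cos\vartheta .
\]
By \eqref{E:U}, the subharmonic function
\[
v(\zeta)=\log|g(\zeta)|+C\log(|\zeta|/C\mu)-C\mu\re\zeta
\]
is nonpositive in $S$ for a suitable $C\ge1$.

H\"older's inequality for the Fourier transform of the zero extension of $f$ gives $\|\nabla f\|\le\mu$. By Poincar\'e's inequality, the norm of $f$ over $\{\dist(x,\p\Omega)<2r\}$ is at most $Cr\mu$. Take $r=c/\mu$ with $c$ small. Then there is a point $x_1$ with $\dist(x_1,\p\Omega)\ge2r$ and $|f(x_1)|\ge c$. We use the above with $x=x_1-r\xi$, so that $g(r)=f(x_1)$.

Let $I=[h_1/4,h_1/2]$. Choose a domain $\Omega'\Subset\Omega$ with $|\Omega\setminus\Omega'|\le\omega_0/2$ that contains all points at distance at least $\frac14h_1\sin\vartheta_0$ from $\p\Omega$. It contains the segment $x+I\xi$. Put $\epsilon=\min\{1,\|f\|_{L^\infty(\Omega')}\}$, so that $v\le\log\epsilon$ on $I$.

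The map $\zeta\mapsto\zeta^{\pi/2\vartheta}$ and Hopf's lemma show that the harmonic measure of $I$ in $S\setminus I$, seen from $r$, is at least $c'\mu^{-\pi/2\vartheta}$. Therefore
\[
c\le|g(r)|\le C\mu^C\epsilon^{c'\mu^{-\pi/2\vartheta}},
\]
and so $\|f\|_{L^\infty(\Omega')}\ge e^{-C\mu^\gamma}$. By \eqref{E:U}, Lemma \ref{L:vessella} applies to $f$ and $\omega\cap\Omega'$ with $M=e^{C\mu}$. Since $\gamma>1$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
We follow \cite[\S2]{AEWZ}. Fix $\gamma_L<\gamma<2m$ and set $\kappa=\gamma/(2m-\gamma)$. Splitting $u(t)$ at frequency $\mu$, we get from Lemma \ref{L:spectral} that, for $0\le s<t\le T$,
\[
\|u(t)\|\le e^{N(1+\mu^\gamma)}\big(\|u(t)\|_{L^1(\omega)}+e^{-\mu^{2m}(t-s)}\|u(s)\|\big).
\]
By Young's inequality, $N\mu^\gamma\le\frac12\mu^{2m}(t-s)+N'(t-s)^{-\kappa}$. Writing $\epsilon=e^{-\mu^{2m}(t-s)/2}$, we obtain with a new $N$
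\begin{equation}\label{E:interp}
\|u(t)\|\le e^{N(t-s)^{-\kappa}}\big(\epsilon^{-1}\|u(t)\|_{L^1(\omega)}+\epsilon\|u(s)\|\big),\qquad0<\epsilon<1.
\end{equation}

Let $\mathcal D_t$ be the slices of $\mathcal D$. The set $E=\{t:|\mathcal D_t|\ge|\mathcal D|/2T\}$ has positive measure. Put $q=(3/4)^{1/\kappa}$. By \cite[Lemma 2]{AEWZ}, there is a sequence $l_k$ in $(0,T]$, decreasing to a density point of $E$, whose gaps $d_k=l_k-l_{k+1}$ satisfy
\[
d_{k+1}=qd_k,\qquad|E\cap(l_{k+1},l_k)|\ge d_k/3 .
\]
Use \eqref{E:interp} with $s=l_{k+1}$ and $\omega=\mathcal D_t$, and average over $t\in E\cap(l_{k+1}+d_k/6,l_k)$. As $\|u(t)\|$ decreases,
\[
A_k\|u(l_k)\|\le\epsilon^{-1}\int_{l_{k+1}}^{l_k}\|u(t)\|_{L^1(\mathcal D_t)}\,dt+\epsilon\|u(l_{k+1})\|,\qquad A_k=e^{-Nd_k^{-\kappa}},
\]
again with a new $N$. Take $\epsilon=A_k^2$. Since $A_k^4=A_{k+1}^3$,
\[
A_k^3\|u(l_k)\|-A_{k+1}^3\|u(l_{k+1})\|\le\int_{l_{k+1}}^{l_k}\|u(t)\|_{L^1(\mathcal D_t)}\,dt .
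\]
Summation over $k$ gives \eqref{E:obs} with constant $A_1^{-3}$. If $\mathcal D=\omega\times(0,T)$, take $l_k=q^{k-1}T$ to obtain Remark \ref{R:1}.
\end{proof}

\section{Surface waves over a grooved plane}\label{S:3}

For $|b|<1$ let
\[
\mathcal L_b=\p_w^2+\p_y^2+2b\,\p_w+1 .
\]
If $w=\sqrt{1-b^2}\,\theta-bs$ and $\mathcal L_bp=0$, then for every $\kappa>0$
\begin{equation}\label{E:lift}
(\p_s^2+\p_\theta^2+\p_y^2)\big(e^{\mp\kappa s}p(\pm\kappa w,\kappa y)\big)=0 .
\end{equation}
The next lemma deforms the solution $\sin y$ over a flat boundary into one that is dominated by a wave decaying in $y$.

\begin{lemma}\label{L:wave}
There are $b\in(0,1)$, $c\in(0,\frac14)$, $c_0,r_0>0$ and smooth real functions $f(\tau,w)$ and $p(\tau,w,y)$, defined for $\tau\ge0$ and $y\ge f$ and $10$-periodic in $w$, such that:
\begin{enumerate}
\item[(a)] $\mathcal L_bp=0$ for $y>f$, and $p=0$ for $y=f$. When $\tau\le1$, $f=0$ and $p=\sin y$.
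\item[(b)] The function $f$ and each of its derivatives are bounded. The function $p-\sin y$ and each of its derivatives are $O(e^{\tau-4cy})$.
\item[(c)] $f(\tau,w)=f(\tau,0)$ for $|w|\le2r_0$, and $\max_{|w|\le r_0}|\p_yp(\tau,w,f(\tau,0))|\ge c_0e^\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b\ne0$ and $\xi_j=\pi j/5$. For $j\ne0$, let $\gamma_j$ be the square root of $\xi_j^2-2ib\xi_j-1$ with positive real part. In an upper half-plane, the bounded $10$-periodic solutions of $\mathcal L_bp=0$ are
\begin{equation}\label{E:series}
A\cos y+B\sin y+\sum_{j\ne0}c_je^{i\xi_jw-\gamma_jy}.
\end{equation}
Let $\Lambda$ be the Fourier multiplier with symbol $\gamma_j$, where $\gamma_0=0$. It is a real operator of order one, and $\int q\,\Lambda q\,dw\ge0$ for real $q$. Its transpose is the corresponding multiplier for $-b$.

\smallskip
\noindent\emph{Step 1: a decaying solution.} Let $Q=(0,5)\times(-5,0)$. Its first Dirichlet eigenvalue is $2\pi^2/25<1$, so there is a real $e\in C_0^\infty(Q)$ with $\int|\nabla e|^2<\int e^2$. Choose a smooth $5$-periodic function $g$ with $-5<g\le0$, vanishing near $5\Z$, such that the support of $e$ lies in $\{y>g(w)\}$.

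Let $\mathcal V$ be the space of real functions in $H^1(Q)$ that vanish where $y<g(w)$. We extend them by the rule $q(w+5,y)=-q(w,y)$. For $0<\sigma\le1$ set
\[
\mathcal B_\sigma(p,q)=\int_Q\big(\sigma p_wq_w+\sigma^{-1}p_yq_y-2\sigma b\,p_wq-\sigma pq\big)+\int_0^5(q\,\Lambda p)\big|_{y=0}\,dw .
\]
Note that $\int_Qq_wq=0$ for $q\in\mathcal V$.

With the Neumann condition on the top side of $Q$ and the Dirichlet condition on the others, the second eigenvalue of $-\Delta$ is $13\pi^2/100>1$. Hence $\mathcal B_\sigma$ is coercive on the subspace $\mathcal V_1\subset\mathcal V$ that is $L^2$-orthogonal to the first eigenfunction, uniformly in $b$. Moreover $e\notin\mathcal V_1$, so $\mathcal V=\R e\oplus\mathcal V_1$.

By the Lax--Milgram theorem there is a unique $r_\sigma\in\mathcal V_1$ with $\mathcal B_\sigma(e+r_\sigma,\cdot)=0$ on $\mathcal V_1$. The continuous function
\[
J(\sigma)=\mathcal B_\sigma(e+r_\sigma,e)=\mathcal B_\sigma(e+r_\sigma,e+r_\sigma)
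\]
is positive for small $\sigma$, by Poincar\'e's inequality in $y$. As $e$ has zero trace, we have $\mathcal B_1(r_1,e)=\mathcal B_1(e,r_1)+4b\int e_wr_1$. Also $\mathcal B_1(e,r_1)=-\mathcal B_1(r_1,r_1)$. Therefore
\[
J(1)=\mathcal B_1(e,e)-\mathcal B_1(r_1,r_1)+4b\int e_wr_1\le\int\big(|\nabla e|^2-e^2\big)+Cb^2 .
\]
Fix $b>0$ so small that the right side is negative. Then $J(\sigma)=0$ for some $\sigma\in(0,1)$, and $\mathcal B_\sigma(e+r_\sigma,\cdot)$ vanishes on all of $\mathcal V$.

Continue $(e+r_\sigma)(w,y/\sigma)$ to $y>0$ by \eqref{E:series}; only odd $j$ occur. This gives a nonzero $10$-periodic solution of $\mathcal L_bp=0$ in $\{y>\sigma g\}$ that vanishes on the boundary and decays as $y\to\infty$.

\smallskip
\noindent\emph{Step 2: a path to it.} Call $\sigma\in[0,1]$ exceptional if such a decaying solution exists in $\{y>\sigma g\}$ for $\mathcal L_b$ or for $\mathcal L_{-b}$.

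Let $\mathcal H_\sigma$ be the space of real $10$-periodic $H^1$ functions on $\{\sigma g<y<1\}$ that vanish on $y=\sigma g$. Define $\mathcal T_\sigma:\mathcal H_\sigma\times\R\to\mathcal H_\sigma^*$ by
\[
\langle\mathcal T_\sigma(p,\nu),q\rangle=\int\big(\nabla p\cdot\nabla q-2b\,p_wq-pq\big)+\int_{y=1}(\Lambda p-\nu)\,q\,dw ,
\]
with integrals over one period. By G\aa rding's inequality, $\mathcal T_\sigma$ is Fredholm of index one. Its kernel consists of the bounded Dirichlet solutions of $\mathcal L_bp=0$ in $\{y>\sigma g\}$, where $\nu$ is the mean of $p_y$ on $y=1$. Its cokernel consists of the Dirichlet solutions for $\mathcal L_{-b}$ such that both $q$ and $q_y$ have mean zero on $y=1$. These are exactly the decaying ones.

Flatten the boundary by the map $y\mapsto y+\sigma g(w)\chi(y)$, where $\chi$ is smooth and nonincreasing, equal to $1$ at $0$ and to $0$ for $y\ge\frac12$. Then $\mathcal T_\sigma$ becomes an analytic family on fixed spaces.

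Surjectivity is an open condition, so the exceptional set is closed. It is nonempty by Step 1, and it does not contain $0$ by \eqref{E:series}. Let $\sigma_*>0$ be its least element. Replacing $g(w)$ by $g(-w)$ if necessary, we may assume that $\mathcal L_b$ has a decaying solution $p_*\neq0$ at $\sigma_*$.

For $\sigma<\sigma_*$ the operator $\mathcal T_\sigma$ is onto. Its kernel is then a line, and the nonzero elements of the kernel have $(A,B)\ne0$ in \eqref{E:series}. Near $\sigma_*$, the Lyapunov--Schmidt reduction replaces $\mathcal T_\sigma$ by an analytic $d\times(d+1)$ matrix, which has rank $d$ for $\sigma<\sigma_*$. Its signed maximal minors, divided by their common power of $\sigma_*-\sigma$, form a nonvanishing analytic kernel vector.

We thus obtain a smooth family $q_\sigma\ne0$, $0\le\sigma\le\sigma_*$, of bounded Dirichlet solutions, with $(A,B)$ analytic near $\sigma_*$. By elliptic regularity it is jointly smooth up to the boundary. After multiplication by a smooth nonvanishing function of $\sigma$, the first two terms in \eqref{E:series} equal
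\[
(\sigma_*-\sigma)^l\sin(y+\beta(\sigma)),
\]
where $l\ge0$ is an integer, $\beta$ is smooth on $[0,\sigma_*]$ and $\beta(0)=0$.

We now let $\sigma$ be a smooth function of $\tau$ that vanishes for $\tau\le1$, and we put $f=\sigma g+\beta(\sigma)$.
\begin{itemize}
\item If $l\ge1$, take $\sigma<\sigma_*$, with $\sigma=\sigma_*-e^{-\tau/l}$ for large $\tau$. Set $p=(\sigma_*-\sigma)^{-l}q_\sigma(w,y-\beta)$.
\item If $l=0$, take $\sigma=\sigma_*$ for $\tau\ge2$. Set $p=(q_\sigma+h(\tau)p_*)(w,y-\beta)$, where $h$ is smooth, vanishes for $\tau\le2$ and equals $e^\tau$ for large $\tau$.
\end{itemize}
Then (a) holds, and (b) holds if $4c<\min_{j\neq0}\re\gamma_j$.

The solutions $e^{-\tau}p$ are nonzero, and they converge to a nonzero solution as $\tau\to\infty$. By unique continuation, none of these solutions has zero normal derivative on a whole segment of the boundary. Since $g$ vanishes near $0$, compactness gives (c).
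\end{proof}

The wave $\sin y$ does not decay. We shall confine it with the following multiplier.

\begin{lemma}\label{L:mult}
Given $\delta\in(0,1)$ and $Y>0$, there are a polynomial $q$ and $\beta\ge2$ such that $a(\zeta)=q(\zeta)e^{i\beta\zeta}$ satisfies
\[
|a(\zeta)-1|+|a'(\zeta)|\le\delta e^{\delta|\re\zeta|/2},\quad\text{when }|\im\zeta|\le Y+2 .
\]
\end{lemma}

\begin{proof}
Let $\epsilon=\delta/4\pi$ and
\[
a(\zeta)=\prod_{j=J}^{J'}(1-i\epsilon\zeta/j)e^{i\epsilon\zeta/j}.
\]
Write $\zeta=t+iy$ with $|y|\le Y+3$. For large $J$, the squared modulus of the $j$th factor is
\[
\big((1+\epsilon y/j)^2+\epsilon^2t^2/j^2\big)e^{-2\epsilon y/j}\le1+4\epsilon^2t^2/j^2 .
\]
The product formula for $\sinh$ gives $|a|\le e^{\delta|t|/4}$. Also $a\to1$ locally uniformly as $J\to\infty$, uniformly in $J'$. Hence $|a-1|e^{-\delta|t|/2}\to0$ uniformly in the strip, and Cauchy's estimate takes care of $a'$. Fix $J$ large, and then $J'$ so that $\epsilon\sum_{j=J}^{J'}j^{-1}\ge2$.
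\end{proof}

\section{Correction of approximate solutions in a thin wedge}\label{S:4}

From now on, points of $\R^3$ are written $(x,y)$ with $x\in\R^2$, and $s=|x|-1$. Let $0<s_-<s_+<\frac18$ and $0<\alpha<\frac14$. Suppose that $\eta(s)>0$, $H(s)$ and $F(x)$ are given for $s_-/4<s<4s_+$, and set
\[
D=\{s_-/4<s<4s_+,\ F(x)<y<\alpha s\},\qquad d=\eta\,(y-F),\qquad P=\Delta-W(y).
\]
We call $\{y=F\}$ the floor and $\{y=\alpha s\}$ the roof. The local unit of length is $1/\eta$. We assume the following, for some $K\ge1$ and some open set $\mathcal O\subset D$.
\begin{enumerate}
\item[(H1)] $|\eta'|\le K\eta/s$ and $|H'|\le K\eta$. Also $H''\ge-K\eta/s$ as a distribution.
\item[(H2)] $F$ is smooth, $|F|\le\alpha s/2$, and $|\nabla^lF|\le K\eta^{l-1}$ for $l=1,2,3$. Also $|F(x)-F(x')|\le K/\eta(s)$ when $|x-x'|\le s/2$.
\item[(H3)] $W$ is smooth, $W'\ge0$, and $|W|\le K\eta^2(1+d)$ in $D$.
\item[(H4)] Each point of the floor is within $K/\eta$ of a ball of radius $1/K\eta$ contained in $\mathcal O$.
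\end{enumerate}

\begin{lemma}\label{L:corr}
Given $K$ and $c\in(0,1)$ there are $\alpha_0>0$ and $C$, and for each $\alpha\le\alpha_0$ there is $R_0$, such that the following holds if $s\eta\ge R_0$ throughout. For every $E$ with $|E|\le\eta^2e^{H-3cd}$ there is a function $v$ on $\overline D\cap\{s_-\le s\le s_+\}$, of class $C^1$ and vanishing on the floor and the roof, such that $Pv-E$ is a bounded function that vanishes outside $\mathcal O$, and
\[
\eta|v|+|\nabla v|\le C\eta\,e^H(1+d)^C .
\]
\end{lemma}

\begin{proof}
Cover the annulus $\{s_-/2\le s\le2s_+\}$ by finitely many discs $|x-x_i|<1/\eta_i$, with centers in it and $\eta_i|x_i-x_j|\ge\frac12$ for $i\neq j$. The subscript $i$ denotes the value at $x_i$. Let $C_i$ be the part of $D$ above the $i$th disc.

Let $\varphi\in C^\infty(\overline D)$ vanish on the floor and the roof and be supported in $\{s_-/2<s<2s_+\}$. Put
\[
n_i=\|e^{-2cd}\varphi\|_{L^2(C_i)},\qquad M_i=\eta_i^{1/2}e^{H_i}.
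\]
We shall prove that
\begin{equation}\label{E:dual}
\sum_iM_in_i\le C\sum_iM_i\Big(\eta_i^{-2}\|P\varphi\|_{L^2(C_i)}+\eta_i^{3/2}\|\varphi\|_{L^1(C_i\cap\mathcal O)}\Big).
\end{equation}

\smallskip
\noindent\emph{Step 1: a Carleman estimate.} Fix $i$. Move the origin to $(x_i,F_i)$, dilate by $\eta_i$, and put $R=s_i\eta_i$. On the disc $|x|\le R/4$ the hypotheses give the following. The function $\eta$ is comparable to $\eta_i$. The floor lies in $|y|\le K$. The roof has slope $\alpha$ and height between $\alpha R/4$ and $2\alpha R$. The rescaled potential satisfies $W\ge-C$. Finally,
\[
H(x)\ge H_i+\mathbf p\cdot x-K_1|x|^2/R,\qquad|\mathbf p|\le K,\quad K_1=K_1(K).
\]

For $y\ge Y$ define $\varrho=y^{-2}+R^{-1}$ and
\[
\phi=\mathbf p\cdot x-cy-(K_1+1)\frac{|x|^2}R-3\log|(x,y)|+M\Big(\frac{y^2}R-\log y\Big).
\]
We choose $M$ large, then $Y>K+2$ large, then $\alpha_0$ small, and then $R_0$ large. With this order of choices,
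\[
\phi_y\le-\tfrac c2,\qquad|\nabla\phi|\le C,\qquad\nabla^2\phi\ge\varrho\,(M\,e_y\otimes e_y-C\,\mathrm{Id}),\qquad|\Delta^2\phi|\le\varrho,
\]
where $C$ does not depend on $M$. The outer normal derivative $\p_\nu\phi$ is negative on the roof.

Let $z$ be smooth, supported in $\{y>Y,\ |x|\le R/5\}$ and zero on the roof. Write $e^\phi Pe^{-\phi}=\mathcal S+\mathcal A$, where
\[
\mathcal S=\Delta+|\nabla\phi|^2-W,\qquad\mathcal A=-2\nabla\phi\cdot\nabla-\Delta\phi .
\]
Integration by parts gives
\begin{multline*}
2\int\mathcal Sz\,\mathcal Az=4\int\nabla^2\phi(\nabla z,\nabla z)-2\int_{\rm roof}\p_\nu\phi\,|\p_\nu z|^2\\
+\int\big(4\nabla^2\phi(\nabla\phi,\nabla\phi)-\Delta^2\phi-2\phi_yW'\big)z^2 .
\end{multline*}
The roof term and the term with $W'$ are nonnegative. Hence
\[
\|(\mathcal S+\mathcal A)z\|^2\ge\|\mathcal Sz\|^2+\int\varrho\,\big((Mc^2-C)z^2-C|\nabla z|^2\big).
\]
On the other hand, $W\ge-C$ gives
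\[
\int\varrho|\nabla z|^2=-\int\varrho z\,\mathcal Sz+\int\big(\varrho(|\nabla\phi|^2-W)+\tfrac12\Delta\varrho\big)z^2\le\int\varrho(\mathcal Sz)^2+C\int\varrho z^2 .
\]
As $\varrho$ is small and $M$ is large, we conclude that
\begin{equation}\label{E:carl}
\int\varrho z^2\le\|e^\phi P(e^{-\phi}z)\|^2 .
\end{equation}
From here on the constants may depend on $M$ and $Y$.

Apply \eqref{E:carl} to $z=e^\phi\chi\varphi$, where the cutoff $\chi$ equals $1$ on $\{y\ge Y+1,\ |x|\le R/6\}$. On $|x|\le1$ we have $\varrho^{1/2}e^\phi\ge e^{-2cy}/C$. On the whole support of $\chi$,
\[
e^\phi\le Ce^{H(x)-H_i}(1+|x|)^{-3}e^{-|x|^2/R}.
\]
The terms $\nabla\chi\cdot\nabla\varphi$ are estimated by Caccioppoli's inequality on unit cells, which needs only $W\ge-C$. Moreover $\|\varphi\|_{L^2(C_j)}\le e^{C\alpha R}n_j$ for the columns involved.

Returning to the original variables, we obtain
\[
e^{H_i}n_i\le C\sum_{|x_j-x_i|\le s_i/4}\frac{e^{H_j}\big(\|\varphi\|_{L^2(Z_j)}+\eta_j^{-2}\|P\varphi\|_{L^2(C_j)}+e^{(C\alpha-1/40)R}\,n_j\big)}{(1+\eta_i|x_i-x_j|)^3},
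\]
where $Z_j=C_j\cap\{d<Y_1\}$ and $Y_1=Y_1(K,c)$. Multiply by $\eta_i^{1/2}$ and sum over $i$. The kernel is summable, because the $x_i$ lie in a plane. If $\alpha_0$ is small and $R_0$ is large, the last term is absorbed, and we get
\begin{equation}\label{E:layer}
\sum_iM_in_i\le C\sum_iM_i\big(\|\varphi\|_{L^2(Z_i)}+\eta_i^{-2}\|P\varphi\|_{L^2(C_i)}\big).
\end{equation}

\smallskip
\noindent\emph{Step 2: the layer near the floor.} Let
\[
Z_i'=\{\eta_i|x-x_i|<Y_2,\ 0<\eta_i(y-F(x))<Y_2\}.
\]
We fix $Y_2$ so large that $Z_i'$ contains $Z_i$, with room to spare, and a ball from (H4). We claim that for every $\epsilon>0$
\begin{equation}\label{E:cell}
\|\varphi\|_{L^2(Z_i)}\le\epsilon\|\varphi\|_{L^2(Z_i')}+C_\epsilon\big(\eta_i^{-2}\|P\varphi\|_{L^2(Z_i')}+\eta_i^{3/2}\|\varphi\|_{L^1(Z_i'\cap\mathcal O)}\big),
\end{equation}
with $C_\epsilon$ depending only on $\epsilon$, $K$ and $c$.

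If not, rescaling gives a sequence of uniformly Lipschitz floors, uniformly bounded potentials and functions $\varphi$. These functions have norm $1$ on $Z_i$ and norm at most $1/\epsilon$ on $Z_i'$, and the last two terms in \eqref{E:cell} tend to $0$. Extend them by zero below the floor. By Caccioppoli's inequality they are locally bounded in $H^1$, so a subsequence converges locally in $L^2$ to a nonzero function.

The limit vanishes below the limit floor. Above it, the limit solves $\Delta\varphi=W_\infty\varphi$ with $W_\infty$ bounded, and it vanishes on a ball. This contradicts unique continuation and proves \eqref{E:cell}.

Each $Z_i'$ meets boundedly many columns, on which the weights $M_j$ are comparable to $M_i$. So \eqref{E:dual} follows from \eqref{E:layer} and \eqref{E:cell} with $\epsilon$ small.

\smallskip
\noindent\emph{Step 3: duality.} By the Cauchy--Schwarz inequality, $|\int E\varphi|\le C\sum_iM_in_i$. By \eqref{E:dual} and the Hahn--Banach theorem, there are $v$ and a function $E_1$ vanishing outside $\mathcal O$ such that
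\[
\int vP\varphi=\int(E+E_1)\varphi
\]
for all $\varphi$ as above, with
\[
\|v\|_{L^2(C_i)}\le C\eta_i^{-3/2}e^{H_i},\qquad|E_1|\le C\eta^2e^H .
\]
The floor and the roof are smooth. Hence $v$ is locally in $H^2$ up to them, vanishes on them, and solves $Pv=E+E_1$. Local $W^{2,q}$ estimates at scale $1/\eta$, with $q>3$, together with (H2) and (H3), give the $C^1$ bound.
\end{proof}

\section{Failure of observability for the heat equation}\label{S:5}

Let $(1+s,\theta)$ be polar coordinates for $x$, and let $b$, $c$, $f$, $p$ be as in Lemma \ref{L:wave}. Set
\[
w=\sqrt{1-b^2}\,\theta-bs,\qquad Z=\p_s+\frac b{\sqrt{1-b^2}}\,\p_\theta,
\]
so that $Zw=0$. For a positive integer $k$ let
\[
\lambda=k^2-\tfrac14,\qquad W(y)=\lambda\big((1-y)^{-2}-1\big),\qquad s_-=k^{-2/3},\quad s_+=k^{-1/6},
\]
and $P=\Delta-W$.

\begin{lemma}\label{L:3d}
There are $\alpha\in(0,\frac14)$ and $C$ such that, for each large $k$, there is a Lipschitz function $F$ on $\R^2$, supported in $\{s_-\le s\le s_+\}$, with
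\[
|F|\le\alpha|s|/2,\qquad|\nabla F|\le C,\qquad|ZF|\le\alpha/4,
\]
and there is a nonzero $u\in H^1_0(\{0<s<1,\ F<y<\alpha s\})$, supported in the same range of $s$, with $\|Pu\|\le e^{-k^3/C}\|u\|$.
\end{lemma}

\begin{proof}
We choose small parameters $\alpha$, $\delta$, $\e$, in this order, and then let $k\to\infty$. Unless stated otherwise, the constants $C$ and $O(\cdot)$ are independent of all four. The symbol $o(1)$ refers to $k\to\infty$ with $\alpha,\delta,\e$ fixed. We work in the range $s_-/4<s<4s_+$.

Fix $Y>1+\sup|f|$, and let $a$ be given by Lemma \ref{L:mult}. We require $\e\le\delta$ to be such that $-\e^{-2/3}$ is a zero of the Airy function. Then a multiple $\mathcal Y$ of $\mathrm{Ai}(\e^{1/3}y-\e^{-2/3})$ satisfies
\[
\mathcal Y''=(\e y-1)\mathcal Y,\qquad\mathcal Y(0)=0,\qquad\mathcal Y'(0)=1 .
\]
It decays faster than any exponential as $y\to+\infty$, and $\mathcal Y-\sin y=O(\e)$ in $C^2([0,Y+1])$. Put $\eta_0=(2\lambda/\e)^{1/3}$, so that $W=\e\eta_0^3\,y\,(1+O(y))$.

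\smallskip
\noindent\emph{Step 1: the scales.} Let $s_1=k^{-1/2}$ and $s_2=k^{-1/3}$. We call $[s_1,s_2]$ the core. Fix smooth nondecreasing functions $\Theta$ and $\Psi$ such that
\[
\Theta(r)=\begin{cases}1,&r\le2,\\ r^{18},&r\ge3,\end{cases}\qquad
\Psi(r)=\begin{cases}-1,&r\le-0.45,\\ 1,&r\ge-0.4.\end{cases}
\]
Define $\eta$, $\psi$ and $G$ by
\[
\eta=\eta_0\,\Theta(s/s_2)\,\Theta(s_1/s),\qquad\psi=\Psi(\log s/\log k),\qquad G'=-\eta\psi,\quad\max G=0 .
\]
Then $\eta\ge\eta_0$, $s\eta\ge k^{1/6}/C$, and $|\eta^{(l)}|\le C\eta s^{-l}$ for $l\le3$. Outside the core we have $G'=\mp\eta$. Here and below, the upper sign refers to $s\ge s_2$ and the lower sign to $s\le s_1$.

The points $(1+\delta)^js_2$ and $(1+\delta)^{-j}s_1$, $j\ge0$, will be called nodes. Put $\tau=0$ in the core. Between consecutive nodes $\nu$ and $\nu'=(1+\delta)\nu$, put
\[
\tau(s)=\eta(\nu)(s-\nu)(\nu'-s)/\nu .
\]
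On that interval, let $\kappa$ be a number closest to $\eta(\nu)$ with $2\pi\kappa\sqrt{1-b^2}\in10\Z$. Then
\begin{equation}\label{E:slow}
\kappa/\eta=1+O(\delta),\qquad\tau'=O(\delta\eta),\qquad\tau''=O(\eta/s),\qquad\tau=O(\delta^2s\eta).
\end{equation}
At the nodes $\tau'$ jumps upwards. Hence $H=G+\tau$ satisfies (H1).

On $[s_-,4s_-]\cup[s_+/4,s_+]$ we have $G\le-s\eta/C$ and $s\eta\ge k^3/C$. So, for small $\delta$,
\begin{equation}\label{E:ends}
H\le-k^3/C\quad\text{on }[s_-,4s_-]\cup[s_+/4,s_+].
\end{equation}

The first version of the floor is
\[
F_0=\frac{\psi^2-1}{\e\eta_0}\ \text{ in the core},\qquad F_0=\frac1\eta f(\tau,\pm\kappa w)\ \text{ outside the core}.
\]
It is $2\pi$-periodic in $\theta$. It vanishes near the nodes, so it is smooth. It satisfies (H2) with $K=O(1)$; in the core this is because $\psi'=O(1/(s\log k))$. Moreover $F_0=o(s)$, and $Zw=0$ and \eqref{E:slow} give
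\begin{equation}\label{E:ZF}
ZF_0=O(\delta).
\end{equation}
Put $d=\eta(y-F_0)$. Then (H3) holds with $K=O(1)$. Outside the core we have $d=\eta y+O(1)$ and $|W|\le C\e\eta^2(1+d)$.

\smallskip
\noindent\emph{Step 2: an approximate solution.} Fix smooth cutoffs $\chi$ and $\chi_1$, with $\chi=1$ on $(-\infty,Y]$, $\chi=0$ on $[Y+1,\infty)$, $\chi_1=1$ on $[-1,1]$ and $\chi_1=0$ off $[-2,2]$. For a node $\nu$, write $\zeta=\eta(\nu)(\pm(s-\nu)+iy)$ and set
\[
V_\nu=\begin{cases}-e^{G(\nu)}\im\big(a(\zeta)e^{-\zeta}\big),&\nu\ne s_1,s_2,\\
e^{G(s)}\mathcal Y(\eta_0y),&\nu=s_1,s_2,\end{cases}
\qquad V=\sum_\nu\chi_1\Big(\frac{\re\zeta}{\log k}\Big)V_\nu .
\]
The terms of this sum have disjoint supports. In the core, define
\[
u_0=e^G\big(\chi(d)\sin d+(1-\chi(d))\mathcal Y(d)\big).
\]
Outside the core, with $S=e^G\sin\eta y$, define
\begin{equation}\label{E:u0}
u_0=e^G\big(p(\tau,\pm\kappa w,\eta y)-\sin\eta y\big)+\chi(\eta y)S+(1-\chi(\eta y))V .
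\end{equation}
The first term vanishes near the nodes, and the two definitions agree near $s_1$ and $s_2$. Thus $u_0$ is smooth. For $d\le1$ it equals $e^G\sin d$ in the core and $e^Gp$ outside, so it vanishes on $y=F_0$. We claim that
\begin{equation}\label{E:err}
|Pu_0|\le C\delta\,\eta^2e^{H-3cd}.
\end{equation}
Let $\Delta_0=\p_s^2+\p_\theta^2+\p_y^2$. The difference $\Delta-\Delta_0=O(1)\p_s+O(s)\p_\theta^2$ contributes only $o(1)\eta^2e^{H-3cd}$ to each of the terms below.

Consider first the core. There $\e\eta_0y=\e d+\psi^2-1$, and therefore
\[
\psi^2\mathcal Y(d)+\mathcal Y''(d)-\e\eta_0y\,\mathcal Y(d)=0 .
\]
The other terms in $\eta_0^{-2}e^{-G}P(e^G\mathcal Y(d))$ come from the derivatives of $\psi$ and from $W-\e\eta_0^3y$. They are $o(1)e^{-d}$. Replacing $\mathcal Y$ by $\sin$ near the floor costs $O(\e)$, on the set $d\le Y+1$. This proves \eqref{E:err} in the core.

Outside the core, $\mathcal L_b(p-\sin y)=0$. By \eqref{E:lift}, \eqref{E:slow} and Lemma \ref{L:wave}(b), applying $P$ to the first term of \eqref{E:u0} gives
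\[
O(\delta)\,\eta^2(1+d)^2e^{H-4cd}.
\]
Applying $P$ to the other two terms gives
\begin{equation}\label{E:three}
\chi PS+(1-\chi)PV+[P,\chi](S-V),\qquad\chi=\chi(\eta y).
\end{equation}
The first summand is $O(\e)\eta^2e^G$, and it is supported in $\eta y\le Y+1$.

For the second summand, note that on the support of the $\nu$th term of $V$
\begin{equation}\label{E:node}
G(s)=G(\nu)-\re\zeta+o(1),\qquad\eta(s)=(1+o(1))\eta(\nu),\qquad\tau\ge\delta|\re\zeta|/2 .
\end{equation}
Since $a$ is a polynomial times $e^{i\beta\zeta}$ with $\beta\ge2$, it follows that for $y\ge0$ and $l\le2$
\begin{equation}\label{E:V}
|\nabla^lV_\nu|\le C'\eta^le^{H-\delta|\re\zeta|/4-d}.
\end{equation}
For $\nu\ne s_1,s_2$, the constant $C'$ depends only on $a$ and $\delta$, and $\Delta_0V_\nu=0$. We take $\e$ so small that $C'\e\le\delta$; then $PV_\nu$ obeys the bound in \eqref{E:err}. For $\nu=s_1,s_2$, the constant $C'$ depends on $\e$. But then $(\Delta_0-\e\eta_0^3y)V_\nu=0$, so $PV_\nu=o(1)\eta^2e^{H-3cd}$. The derivatives of $\chi_1$ are supported where $|\re\zeta|\ge\log k$, and their contribution is $o(1)\eta^2e^{H-3cd}$ by \eqref{E:V}.

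The third summand in \eqref{E:three} is supported in $Y\le\eta y\le Y+1$. In that strip,
\[
|S-V|+\eta^{-1}|\nabla(S-V)|\le C\delta e^H .
\]
Indeed, where $|\re\zeta|\le\log k$ for some node, this follows from \eqref{E:node} and Lemma \ref{L:mult}, or from $\mathcal Y-\sin y=O(\e)$. Elsewhere $\tau\ge\frac12\delta\log k$, and $S$, $V$ and their rescaled gradients are all $o(e^H)$. This completes the proof of \eqref{E:err}.

We also have $|u_0|+\eta^{-1}|\nabla u_0|\le C''e^{H-4cd}$, with $C''$ independent of $k$. We may therefore multiply $u_0$ by $\chi_1(4y/\alpha s)$ without spoiling \eqref{E:err}. We do so and keep the name $u_0$. It now vanishes on the roof.

\smallskip
\noindent\emph{Step 3: an exact solution.} The operator $\mathcal L_b$ is even in $y$. So $p$ extends by odd reflection, as a solution, across the flat part of the boundary in Lemma \ref{L:wave}(c). In the core, $\sin d$ is already defined for $d<0$.

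By Lemma \ref{L:wave}(b) and (c), there are fixed $r_1,c_1>0$ and disjoint discs $|x-x_l|<r_1/\eta_l$ with two properties. First, every point of the annulus is within $C/\eta$ of one of the discs. Second, above each disc the function $u_0$ extends to $|d|\le r_1$, still satisfies \eqref{E:err}, and obeys
\begin{equation}\label{E:flux}
|\p_yu_0|\ge c_1\eta e^H,\qquad\eta|\nabla u_0|+|\nabla^2u_0|\le C\eta^2e^H\qquad(|d|\le r_1).
\end{equation}
Fix a smooth function $h$ on $\R^2$ with $0<h\le\frac12$ in the open unit disc and $h=0$ outside it. Lower the floor over the discs by setting
\[
\ell(x)=\sum_l\frac{r_1}{\eta_l}\,h\Big(\frac{\eta_l(x-x_l)}{r_1}\Big),\qquad F_1=F_0-\ell,\qquad\mathcal O=\{F_1<y<F_0-\ell/2\}.
\]
For large $k$, conditions (H1)--(H4) hold for the floor $F_1$, with $K$ independent of $\alpha,\delta,\e$ and $k$. We now fix $\alpha=\alpha_0(K,c)$.

Apply Lemma \ref{L:corr} to $Pu_0$, using \eqref{E:err}. We obtain $v$, defined for $s_-\le s\le s_+$ and vanishing on $y=F_1$ and on the roof, such that
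\[
u_1=u_0-v\ \text{ solves }Pu_1=0\text{ outside }\overline{\mathcal O},\qquad|\nabla v|\le C\delta\eta e^H\ \text{ for }d\le1 .
\]

Outside the discs, $F_1=F_0$ and $u_1$ vanishes on $y=F_0$; there we put $F_2=F_0$. Over a disc, the vanishing of $v$ on $y=F_1$ gives $|v|\le C\delta\eta e^H\ell$ for $|y-F_0|\le\ell$. By \eqref{E:flux}, if $\delta$ is small, $u_1(x,\cdot)$ has exactly one zero $F_2(x)$ in this interval, and
\[
|F_2-F_0|\le C\delta\ell\le\ell/4 .
\]
Compare $\nabla F_2=-\nabla_xu_1/\p_yu_1$ at $y=F_2$ with $\nabla F_0=-\nabla_xu_0/\p_yu_0$ at $y=F_0$. By \eqref{E:flux}, $|\nabla(F_2-F_0)|\le C\delta$.

The function $F_2-F_0$ is continuous and vanishes off the discs, so this gradient bound holds globally in the Lipschitz sense. Together with \eqref{E:ZF}, it gives $|ZF_2|\le C\delta$. We fix $\delta$ so that $C\delta\le\alpha/8$.

The set $\mathcal O$ lies below the graph of $F_2$. Hence $Pu_1=0$ in $\{F_2<y<\alpha s\}$, and $u_1$ vanishes on the lower and upper boundaries of this region.

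\smallskip
\noindent\emph{Step 4: cutting off.} Take cutoffs $\chi_2(s)$ and $\chi_3(s)$ with $l$th derivatives $O(s^{-l})$. Let $\chi_2$ be supported in $(s_-,s_+)$ and equal to $1$ on $[2s_-,s_+/2]$. Let $\chi_3$ be supported in $(2s_-,s_+/2)$ and equal to $1$ on $[4s_-,s_+/4]$. Set
\[
F=\chi_2F_2,\qquad u=\chi_3u_1 .
\]
Since $F_2=o(s)$, the function $F$ has the stated properties.

We have $Pu=[P,\chi_3]u_1$ and $|u_1|+|\nabla u_1|\le k^Ce^H$. So $\|Pu\|\le e^{-k^3/C}$ by \eqref{E:ends}. On the other hand, \eqref{E:flux} at a disc near a maximum point of $G$ gives $\|u\|\ge k^{-C}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:quasi}]
Choose $k_j\to\infty$ so fast that the intervals $[k_j^{-2/3},k_j^{-1/6}]$ are disjoint. Let $F$ be the sum of the corresponding floors from Lemma \ref{L:3d}, let $u_j$ be the corresponding functions, and put $\lambda_j=k_j^2-\frac14$. Define
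\begin{gather*}
D=\{(x,y):0<s<1,\ F(x)<y<\alpha s\},\\
\Omega=\{(x,x')\in\R^2\times\R^2:(x,1-|x'|)\in D\}.
\end{gather*}

We check that $D$ is Lipschitz. Near $s=1$ its boundary consists of smooth surfaces that meet transversally. Elsewhere $D=\{\Phi>0\}$, where $\Phi=\min\{y-F,\ \alpha s-y\}$ is a Lipschitz function. The field $X=Z+\frac\alpha2\p_y$ is constant in the coordinates $(s,\theta,y)$, and
\[
X(y-F)\ge\alpha/4,\qquad X(\alpha s-y)=\alpha/2\qquad\text{a.e.}
\]
Hence $X\Phi\ge\alpha/4$ a.e., and $\{\Phi>0\}$ is locally the region above a Lipschitz graph in the direction $X$. This includes the points of the edge $s=0$.

The Lipschitz graph property is preserved by smooth changes of coordinates and by taking the product with a circle. So $\Omega$ is a bounded Lipschitz domain. Let $\Sigma=\{|x|=|x'|=1\}$.

In polar coordinates $(\rho,\vartheta)$ for $x'$, put
\[
U_j=\rho^{-1/2}u_j(x,1-\rho)\cos k_j\vartheta .
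\]
Then $U_j\in H^1_0(\Omega)$, and
\[
(\Delta+\lambda_j)U_j=\rho^{-1/2}(Pu_j)(x,1-\rho)\cos k_j\vartheta .
\]
The supports of the $U_j$ shrink to $\Sigma$. After normalization, Lemma \ref{L:3d} gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
If $n>4$, multiply $\Omega$ by the cube $(0,1)^{n-4}$, $\Sigma$ by its closure, and $U_j$ by its first Dirichlet eigenfunction. This only shifts $\lambda_j$ by a constant.

Put $\epsilon_j=\|(\Delta+\lambda_j)U_j\|$, and let $u$ solve the heat equation with datum $U_j$. Duhamel's formula gives
\[
\|u(t)-e^{-\lambda_jt}U_j\|\le t\epsilon_j .
\]
For large $j$, $U_j$ vanishes on $\omega$. Therefore
\[
\|u(T)\|\ge e^{-\lambda_jT}-T\epsilon_j,\qquad\|u\|_{L^2(\omega\times(0,T))}\le T^{3/2}\epsilon_j .
\]
By Lemma \ref{L:quasi}, $\epsilon_je^{\lambda_jT}\to0$ for every $T$, and the theorem follows.
\end{proof}

\section{Applications to control theory}\label{S:6}

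Consider the controlled problem
\begin{equation}\label{E:control}
\p_tu+(-\Delta)^mu=\chi_{\mathcal D}f,\qquad u(0)=u_0,
\end{equation}
with the boundary conditions in \eqref{E:evol}. The usual duality between observability and null controllability (see \cite[\S5]{AEWZ}) turns Theorem \ref{T:1}, applied to the time reflection of $\mathcal D$, into the following.

\begin{corollary}
Under the hypotheses of Theorem \ref{T:1}, there is $N$ such that for each $u_0\in L^2(\Omega)$ there is a control $f$ with $\|f\|_{L^\infty}\le N\|u_0\|$ for which the solution to \eqref{E:control} satisfies $u(T)=0$.
\end{corollary}

In the opposite direction we have the following.

\begin{corollary}
Let $m=1$, and let $\Omega$ and $\omega$ be as in Theorem \ref{T:2}. For every $T>0$ there is $u_0\in L^2(\Omega)$ that no control in $L^2(\omega\times(0,T))$ drives to zero at time $T$. Moreover, there is no $N$ such that $\|f\|\le Ne^{N\mu}\|f\|_{L^2(\omega)}$ for all $\mu>0$ and $f\in E_\mu$.
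\end{corollary}

\begin{proof}
The first claim is the dual form of Theorem \ref{T:2}. For the second, let $f_j$ be the projection of $U_j$ onto $E_\mu$, with $\mu^2=\lambda_j+1$. The spectral theorem gives $\|f_j-U_j\|\le\epsilon_j$. Hence $\|f_j\|\to1$, while $\|f_j\|_{L^2(\omega)}\le\epsilon_j\le e^{-\mu^3/C}$ for large $j$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ARRV} G. Alessandrini, L. Rondi, E. Rosset, S. Vessella, \emph{The stability for the Cauchy problem for elliptic equations}, Inverse Problems 25 (2009), 123004.
\bibitem{AE} J. Apraiz, L. Escauriaza, \emph{Null-control and measurable sets}, ESAIM Control Optim. Calc. Var. 19 (2013), 239--254.
\bibitem{AEWZ} J. Apraiz, L. Escauriaza, G. Wang, C. Zhang, \emph{Observability inequalities and measurable sets}, J. Eur. Math. Soc. 16 (2014), 2433--2475.
\bibitem{BP} J. A. B\'arcena-Petisco, \emph{Null controllability of the heat equation in pseudo-cylinders by an internal control}, ESAIM Control Optim. Calc. Var. 26 (2020), 122.
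\bibitem{BM} N. Burq, I. Moyano, \emph{Propagation of smallness and control for heat equations}, J. Eur. Math. Soc. 25 (2023), 1349--1377.
\bibitem{Cardona} D. Cardona, \emph{Spectral inequalities for elliptic pseudo-differential operators on closed manifolds}, arXiv:2209.10690.
\bibitem{EMZ} L. Escauriaza, S. Montaner, C. Zhang, \emph{Observation from measurable sets for parabolic analytic evolutions and applications}, J. Math. Pures Appl. 104 (2015), 837--867.
\bibitem{EMZ2} L. Escauriaza, S. Montaner, C. Zhang, \emph{Analyticity of solutions to parabolic evolutions and applications}, SIAM J. Math. Anal. 49 (2017), 4064--4092.
\bibitem{Filonov} N. Filonov, \emph{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci. 106 (2001), 3078--3086.
\bibitem{HST} A. Hessel, J. Schmoys, D. Y. Tseng, \emph{Bragg-angle blazing of diffraction gratings}, J. Opt. Soc. Amer. 65 (1975), 380--384.
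\bibitem{H} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.
\bibitem{LR} G. Lebeau, L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.
\bibitem{LRR} J. Le Rousseau, L. Robbiano, \emph{Spectral inequality and resolvent estimate for the bi-Laplace operator}, J. Eur. Math. Soc. 22 (2020), 1003--1094.
\bibitem{Miller} L. Miller, \emph{A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups}, Discrete Contin. Dyn. Syst. Ser. B 14 (2010), 1465--1485.
\bibitem{PW} K. D. Phung, G. Wang, \emph{An observability estimate for parabolic equations from a measurable set in time and its applications}, J. Eur. Math. Soc. 15 (2013), 681--703.
\bibitem{Plis} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963), 95--100.
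\bibitem{Vessella} S. Vessella, \emph{A continuous dependence result in the analytic continuation problem}, Forum Math. 11 (1999), 695--703.
\bibitem{WZ} M. Wang, C. Zhang, \emph{Observability from measurable sets for heat equations with bounded space-time potentials}, arXiv:2611.16811.
\bibitem{ZR} E. W.-B. Zongo, L. Robbiano, \emph{Null-controllability for a fourth order parabolic equation under general boundary conditions}, arXiv:2309.02181.
\end{thebibliography}

\end{document}
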